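\documentclass[11pt]{article}
\usepackage[margin=0.8in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\proj}[1]{|#1\rangle\!\langle#1|}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\pg}{p_{\mathrm{guess}}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\rQ}{\mathrm{Q}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Optimal Quantum Channel Coding Is NP-Hard to Approximate\\ Within Any Constant Factor}
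\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How faithfully can a quantum system be sent through a given noisy channel? For classical messages and channels, Barman and Fawzi identified the corresponding question as a coverage problem and deduced that its approximation threshold is $1-e^{-1}$. We settle whether the fidelity of the best quantum code can also be approximated within a constant factor: it cannot, unless $\mathsf{P}=\mathsf{NP}$. The proof turns any constant gap for the classical coding problem into an arbitrarily large gap for the quantum one. For channels given explicitly by their Choi matrices, it yields the following.
\begin{enumerate}
\item For every $M\geq 2$ and $\eps>0$, it is NP-hard to tell whether one use of a channel transmits an $M$-dimensional system perfectly, or every code has fidelity at most $1/M+\eps$. This remains true with free forward classical communication, where the ratio $1/M$ is optimal.
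\item In the second case, the quantum and private capacities of the channel are also at most $\eps$. Both capacities are therefore NP-hard to approximate within any constant, multiplicative or additive.
\item Unless NP has quasi-polynomial-time algorithms, these capacities cannot be efficiently approximated in dimension $d$ within an additive error $(\log d)^{1-\alpha}$, for any $\alpha\in(0,1)$. An error of $\log d$ is trivial.
\end{enumerate}
\end{abstract}

\section{Introduction}

A basic task in quantum information theory is to protect a quantum system against a known source of noise. Given a channel $\cN$ and a dimension $M$, one looks for an encoder and a decoder whose composition with $\cN$ is close to the identity on $\CC^M$. The usual figure of merit is the entanglement fidelity, and we write $\rF(\cN,M)$ for its optimal value. Over many independent uses, the number of qubits per use that can be sent with fidelity tending to $1$ is the quantum capacity $\rQ(\cN)$. It is at most the private capacity $\rP(\cN)$, the best rate for classical bits that stay hidden from the environment~\cite{Dev05,CWY04}.

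For a classical channel $W$ from $X$ to $Y$, the algorithmic side of the problem is understood. Barman and Fawzi~\cite[Proposition 2.1]{BF18} wrote the best average success probability for $k$ messages as
\begin{equation}\label{eq:coverage}
\rS(W,k)=\frac1k\max_{S\subseteq X,\ |S|\leq k}\ \sum_{y\in Y}\max_{x\in S}W(y|x),
\end{equation}
and observed that this is a submodular problem which contains maximum coverage. The greedy algorithm thus achieves the ratio $1-e^{-1}$, and any larger ratio is NP-hard. Their work prompted a search for quantum counterparts. Approximation algorithms were found for classical-quantum channels~\cite{FSS19} and for entanglement-assisted coding~\cite{OB25}. For $\rF(\cN,M)$ there are iterative heuristics~\cite{RW05}, semidefinite relaxations~\cite{LM15} and a converging semidefinite hierarchy~\cite{BBFS22}, which is efficient when the output dimension is fixed~\cite{CTV23}. None of these is known to give a constant ratio in polynomial time, and the approximability of quantum channel coding is recorded as open in~\cite{OFB24}. The question studied here is whether $\rF(\cN,M)$ admits a constant-factor approximation. As in the classical problem, the channel is given in full: the input is its Choi matrix, with rational entries.

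The results, and their relation to earlier work, are the following.
\begin{itemize}
\item We map a classical instance $(W,k)$ in polynomial time to a quantum channel $\cN$ such that, for any constants $M$, $\gamma$ and $\eps$ chosen in advance,
\begin{equation}\label{eq:intro}
\rS(W,k)=1\ \Rightarrow\ \rF(\cN,M)=1,
\qquad
\rS(W,k)\leq 1-\gamma\ \Rightarrow\ \rF(\cN,M)\leq \frac1M+\eps
\end{equation}
(Theorem~\ref{thm:main}). By~\eqref{eq:coverage} and Feige's theorem on coverage~\cite{Fei98}, no constant ratio is achievable unless $\mathsf{P}=\mathsf{NP}$. The closest earlier hardness results concern classical information sent over a quantum channel. Beigi and Shor~\cite{BS07} proved that computing the Holevo information to inverse-polynomial accuracy is NP-hard. Harrow and Montanaro~\cite{HM13} obtained constant gaps for minimum output entropy, by reductions of subexponential size. Delsol et al.~\cite{DFKR25} proved constant-factor NP-hardness for the trace norm contraction coefficient, which is the advantage over random guessing when one bit is sent. In~\eqref{eq:intro} the gap is in the fidelity itself, and it can be made $1$ versus an arbitrarily small constant.

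\item In the second case of~\eqref{eq:intro} we also prove $\rQ(\cN)\leq\rP(\cN)\leq\eps$. It is thus NP-hard to distinguish a channel that is perfect in a single use from one with almost no capacity (Corollary~\ref{cor:hard}). This needs a bound for inputs entangled across any number of uses, since no fixed number of uses suffices to detect capacity in general~\cite{CEM15}. Bhattacharyya, Mehta and Zhao~\cite{BMZ26} showed that the quantum capacity is QMA-hard for channels described by circuits. In that model the dimension may be exponential in the input length, whereas here it is polynomial.

\item Two of the resulting bounds are optimal or nearly so (Proposition~\ref{prop:tight}). With free forward classical communication, the approximation threshold is exactly $1/M$ for every fixed $M$. For the capacities in dimension $d$, the trivial additive error $\log d$ cannot be lowered to $(\log d)^{1-\alpha}$ unless NP has quasi-polynomial-time algorithms.
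\end{itemize}

\subsection{Outline}
Section~\ref{sec:guess} introduces a version of the objective in~\eqref{eq:coverage} for quantum measurements, and a family of channels whose performance it controls. Section~\ref{sec:main} states the main theorem and proves it by embedding classical channel coding in this family. The standard results that we use are stated in Appendix~\ref{sec:facts}. Logarithms are in base $2$, and trace distance means $\frac12\|\cdot\|_1$.

\section{Quantum channel coding as a guessing problem}
\label{sec:guess}

Let $\ket{\Phi}=M^{-1/2}\sum_{a=1}^M\ket{a}\ket{a}$, where the first factor is a reference system $R$. The optimal fidelity is
\begin{equation}\label{eq:fidelity}
\begin{aligned}
\rF(\cN,M)=\ &\underset{\mathcal{E},\mathcal{D}}{\text{maximize}}
&&\bra{\Phi}\,\big(\id_R\otimes(\mathcal{D}\circ\cN\circ\mathcal{E})\big)(\proj{\Phi})\,\ket{\Phi}\\
&\text{subject to}&&\mathcal{E}\text{ is a channel from $\CC^M$ to the input of $\cN$},\\
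&&&\mathcal{D}\text{ is a channel from the output of $\cN$ to $\CC^M$}.
\end{aligned}
\end{equation}
We write $\rF^{\to}(\cN,M)\geq \rF(\cN,M)$ for the supremum when the encoder may also send the decoder a classical message of any length.

A \emph{split measurement} with $r$ hidden bits on a system $C$ is a POVM $\Gamma=\{\Gamma_{z,u}\}$ whose outcome has a public part $z$, in some finite set, and a hidden part $u\in\FF_2^r$. If $C$ is in the state $\rho$, the best probability of guessing $u$ from $z$ is
\begin{equation}\label{eq:val}
f_\Gamma(\rho)=\sum_z\max_u\tr(\Gamma_{z,u}\rho).
\qquad\text{We set}\qquad \val(\Gamma)=\max_\rho f_\Gamma(\rho).
\end{equation}
This is the sum of maxima from~\eqref{eq:coverage}, with a quantum state in the role of the code. As $f_\Gamma$ is convex, the maximum is attained at a pure state.

We use the hidden part as an encryption key. Let $D$ be a data system of $m$ qubits. For $\kappa=(a,b)\in\FF_2^{2m}$, let $\sigma_\kappa=\mathsf{X}^a\mathsf{Z}^b$ be the corresponding real Pauli operator on $D$. The channel $\cN_{\Gamma,m}$ has input $CD$. It measures $C$ with $\Gamma$, draws a uniformly random matrix $V\in\FF_2^{2m\times r}$, and applies $\sigma_{Vu}$ to $D$. It outputs $z$, $V$ and the encrypted data, which we call $B$:
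\begin{equation}\label{eq:channel}
\cN_{\Gamma,m}(\rho)=2^{-2mr}\sum_{V,z,u}\proj{z,V}\otimes
\sigma_{Vu}\,\tr_C\!\big[(\Gamma_{z,u}\otimes I)\rho\big]\,\sigma_{Vu}^\dagger .
\end{equation}
The next proposition shows that $\val(\Gamma)$ governs this channel. For $x\geq0$ and $\delta\in(0,1)$, put
\begin{equation}\label{eq:eta}
\varphi(x)=2mx+(1+x)\log(1+x)-x\log x,
\qquad
\eta(\delta)=\varphi\left(2^m\sqrt{\frac{m+1}{\log(1/\delta)}}\right).
\end{equation}
The function $\varphi$ is increasing and concave. For fixed $m$, we have $\eta(\delta)\to0$ as $\delta\to0$.

\begin{proposition}\label{prop:channel}
Let $\Gamma$ be a split measurement and let $\cN=\cN_{\Gamma,m}$.
\begin{enumerate}
\item[(i)] If $\val(\Gamma)=1$, then $\rF(\cN,M)=1$ for all $M\leq2^m$, and $\rQ(\cN)=\rP(\cN)=m$.
\item[(ii)] If $\val(\Gamma)\leq\delta<1$ and $\eta=\eta(\delta)$, then for all $M$,
\[
\rF^{\to}(\cN,M)\leq\frac1M+M\sqrt{2\eta}
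\qquad\text{and}\qquad
\rQ(\cN)\leq\rP(\cN)\leq\eta .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We start with a bound that is used in both parts. Take an ensemble of inputs to $\cN^{\otimes n}$ with classical label $\Theta$, and let $E^n$ be the environment. The Kraus operators of $\cN$ can be chosen so that their index determines $(z,V)$. The environment can therefore produce the classical output by a measurement, and $I(\Theta;E^n)\geq I(\Theta;Z^nV^n)$. Hence
\begin{equation}\label{eq:private}
I(\Theta;Z^nV^nB^n)-I(\Theta;E^n)\leq I(\Theta;B^n|Z^nV^n)\leq nm-H(B^n|Z^nV^n\Theta).
\end{equation}
The last entropy is nonnegative, because the conditioning is classical. So $\rQ(\cN)\leq\rP(\cN)\leq m$ by Fact~\ref{fact:cap}.

If $\val(\Gamma)=1$, there is a state of $C$ for which $u$ is almost surely a function of $z$. The encoder prepares this state and places its input in $D$. The decoder computes $u$ from $z$ and applies $\sigma_{Vu}^\dagger$. This transmits $m$ qubits exactly and proves (i).

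For (ii), the main step is to show that for every $n$ and every input state of $\cN^{\otimes n}$,
\begin{equation}\label{eq:entropy}
H(B^n|Z^nV^n)\geq n(m-\eta).
\end{equation}
Perform the $n$ measurements first, leaving the data untouched. This gives a state on $Z^nU^nD^n$ in which $Z^n$ and $U^n$ are classical. For $j\in[n]$, define
\[
T_j=(Z^n,U_{<j}),\qquad b_j=I(U_j;D^n|T_j),\qquad g_j=\pg(U_j|T_jD^n).
\]
By the chain rule, $\sum_jb_j=I(U^n;D^n|Z^n)\leq nm$. Apart from $Z_j$, the variables in $T_j$ come from measurements on systems other than $C_j$. Conditioned on their values, $C_j$ is in some state $\rho'$ before it is measured, and $f_\Gamma(\rho')\leq\delta$. Therefore
\begin{equation}\label{eq:classicalguess}
\pg(U_j|T_j)\leq\delta .
\end{equation}

Next we bound the help that $D^n$ gives in guessing $U_j$. The number $b_j$ is the relative entropy between the state of $U_jT_jD^n$ and the state
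\[
\sum_{u,t}\Pr[U_j=u,\,T_j=t]\ \proj{u,t}\otimes\rho^t_{D^n},
\]
where $\rho^t_{D^n}$ is the state of $D^n$ given $T_j=t$. Take the guessing strategy that succeeds with probability $g_j$ on the first state. On the second state its guess is a randomized function of $T_j$, so by~\eqref{eq:classicalguess} it succeeds with probability $g'\leq\delta$. Data processing gives
\[
b_j\geq g_j\log\frac{g_j}{g'}+(1-g_j)\log\frac{1-g_j}{1-g'}\geq g_j\log\frac1\delta-1 .
\]
Summing over $j$, we obtain
\begin{equation}\label{eq:avgguess}
\frac1n\sum_{j}g_j\leq\frac{m+1}{\log(1/\delta)} .
\end{equation}

By Fact~\ref{fact:hash}, the key $V_jU_j$ is within trace distance $2^m\sqrt{g_j}$ of being uniform and independent of $V_jT_jD^n$. A uniform and independent Pauli operator replaces $D_j$ by a maximally mixed state that is uncorrelated with the other systems. Now encrypt only the $j$-th data system, and let $\Delta_j$ be the trace distance between the states
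\[
\rho_{B_jV_jT_jD_{<j}}\qquad\text{and}\qquad 2^{-m}I_{B_j}\otimes\rho_{V_jT_jD_{<j}} .
\]
Then $\Delta_j\leq2^m\sqrt{g_j}$, and Fact~\ref{fact:cont} gives $H(B_j|V_jT_jD_{<j})\geq m-\varphi(\Delta_j)$. The systems $Z^nV^nB_{<j}$ can be produced from $V_jT_jD_{<j}$, by drawing the other matrices and applying $\sigma_{V_iU_i}$ to $D_i$ for $i<j$. By the chain rule, data processing and concavity,
\[
H(B^n|Z^nV^n)=\sum_jH(B_j|Z^nV^nB_{<j})\geq\sum_j\big(m-\varphi(\Delta_j)\big)
\geq nm-n\,\varphi\Big(2^m\sqrt{\tfrac1n\textstyle\sum_jg_j}\,\Big).
\]
With~\eqref{eq:avgguess}, this proves~\eqref{eq:entropy}. Applying~\eqref{eq:entropy} to each state of the ensemble bounds~\eqref{eq:private} by $n\eta$. Hence $\rP(\cN)\leq\eta$.

It remains to bound the fidelity. Let $\cN_0(\rho)=\tr_B\cN(\rho)\otimes2^{-m}I_B$ and $\Psi=\cN-\cN_0$. For $n=1$, inequality~\eqref{eq:entropy} says that the relative entropy between $\cN(\rho)$ and $\cN_0(\rho)$ is at most $\eta$. By Pinsker's inequality, $\|\Psi(\rho)\|_1\leq\sqrt{2\eta}$ for every state $\rho$. Splitting an arbitrary operator $A$ into its Hermitian and anti-Hermitian parts and diagonalizing each gives $\|\Psi(A)\|_1\leq2\sqrt{2\eta}\,\|A\|_1$. For a pure state $\omega$ on $R\otimes CD$ with Schmidt coefficients $\sqrt{\lambda_1},\dots,\sqrt{\lambda_M}$, it follows that
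\[
\tfrac12\|(\id_R\otimes\Psi)(\omega)\|_1\leq\sqrt{2\eta}\sum_{a,a'}\sqrt{\lambda_a\lambda_{a'}}\leq M\sqrt{2\eta}.
\]
By convexity the same bound holds for mixed $\omega$. The state $(\id_R\otimes\cN_0)(\omega)$ is separable, since $\cN_0$ outputs a classical register and a fixed state. It stays separable after decoding, so its overlap with $\ket{\Phi}$ is then at most $1/M$. We apply this to the encoded state conditioned on each value of the classical message, and average over that message.
\end{proof}

Channels in which a measured control system selects a unitary on a data system go back to the retrocorrectable channels of Bennett, Devetak, Shor and Smolin~\cite{BDSS06}; see also~\cite{LWZG09}. The encryption is the quantum one-time pad~\cite{AMTW00}. In our use of this design, the measurement will encode an instance of classical channel coding.

\section{From classical to quantum channel coding}
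\label{sec:main}

The classical problem always admits the ratio $1-e^{-1}$, so its hard instances have only a bounded gap. The main theorem says that a bounded gap is all that is needed.

\begin{theorem}\label{thm:main}
Fix an integer $m\geq1$ and $\gamma,\eps\in(0,1)$. There is a deterministic polynomial-time algorithm that takes a classical channel $W$ with rational entries and an integer $1\leq k\leq|X|$, and returns the rational Choi matrix of a quantum channel $\cN$. The output of $\cN$ consists of $m$ qubits and a classical register, and for all $M\leq2^m$,
\begin{align}
\rS(W,k)=1\quad&\Longrightarrow\quad \rF(\cN,M)=1\ \text{ and }\ \rQ(\cN)=\rP(\cN)=m, \label{eq:yes}\\
\rS(W,k)\leq1-\gamma\quad&\Longrightarrow\quad \rF^{\to}(\cN,M)\leq\frac1M+\eps\ \text{ and }\ \rQ(\cN)\leq\rP(\cN)\leq\eps . \label{eq:no}
\end{align}
\end{theorem}

\begin{corollary}\label{cor:hard}
For every $m\geq1$ and $\eps\in(0,1)$, it is NP-hard to distinguish channels that satisfy the conclusion of~\eqref{eq:yes} from channels that satisfy the conclusion of~\eqref{eq:no}. In particular, $\mathsf{P}=\mathsf{NP}$ if a polynomial-time algorithm has either of the following guarantees for all $\cN$:
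\begin{enumerate}
\item[(a)] $(1/M+\eps)\,\rF(\cN,M)\leq\mathrm{Alg}(\cN)\leq\rF(\cN,M)$, for some fixed $M\geq2$ and $\eps\in(0,1)$;
\item[(b)] $\rQ(\cN)/c-c\leq\mathrm{Alg}(\cN)\leq c\,\rQ(\cN)+c$, for some fixed $c\geq1$.
\end{enumerate}
The same holds with $\rF^{\to}$ in place of $\rF$, and with $\rP$ or the coherent information $\rQ^{(1)}$ in place of $\rQ$.
\end{corollary}

\begin{proof}
Take an instance $\{T_x\}_{x\in X}$ of the coverage problem in Fact~\ref{fact:feige}. Following~\cite{BF18}, let $W(\cdot|x)$ be uniform on $T_x$. Each set has size $|Y|/k$, so by~\eqref{eq:coverage} the value $\rS(W,k)$ is the largest fraction of $Y$ that $k$ sets cover. It is therefore NP-hard to distinguish $\rS(W,k)=1$ from $\rS(W,k)\leq2/3$. Now apply Theorem~\ref{thm:main} with $\gamma=1/3$.

An algorithm as in (a) separates the two cases if we take $m=\lceil\log M\rceil$ and error $\eps/2$. For (b), take $m>3c^2$. The output then exceeds $2c$ in the first case and is at most $2c$ in the second. Finally, $\rQ^{(1)}\leq\rQ$ always holds, and a perfect code for $m$ qubits gives $\rQ^{(1)}\geq m$.
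\end{proof}

\paragraph{Comments on the proof}
By Proposition~\ref{prop:channel}, we need a split measurement whose value is $1$ if $W$ has a perfect code and is close to $0$ if $\rS(W,k)\leq1-\gamma$. The intended input is the whole encoder in superposition, $k^{-1/2}\sum_i\ket{i}\ket{x_i}$. One test sends $x_i$ through $W$ and hides a bit of $i$. A state supported on a single message would pass this test, so a second test checks that the message is nearly uniform. It reveals a random pair containing the message and hides the relative phase on that pair. It can be seen as a coherent version of the random-subset channel in~\cite[Section 3.3]{BF18}. Together the two tests give a constant gap.

Amplifying the gap takes some care. Suppose that the non-signaling relaxation of $\rS(W,k)$ has value $1$. The same is then true for tensor powers, so~\cite[Theorem 3.1]{BF18} gives $\rS(W^{\otimes r},k^r)\geq1-e^{-1}$ for every $r$. A block code can thus pass any number of parallel decoding tests with constant probability. We avoid this by asking for many copies and testing a small random subset of them.

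Several ingredients are known from other settings. Witnesses of this form, together with uniformity tests, appear in~\cite{BT09,ABDFS09}, and the pair measurement is essentially that of the hidden matching problem~\cite{BJK04}. Raz~\cite{Raz05} showed that NP can be verified by measuring a state of logarithmically many qubits and then reading one block of a classical proof. That model is close to~\eqref{eq:val}, except that here the classical proof must predict a constant number of measured bits. The choice of conditioning in Lemma~\ref{lem:amplify} follows the chain-rule method of~\cite{RT12,BH13}. We apply it only to the hidden bits, so that the number of copies does not depend on the size of $W$.

\paragraph{Comments on the ratio}
The fidelity $1/M$ is what one obtains by measuring the input in a basis and sending the outcome classically. So~\eqref{eq:no} says that $\cN$ adds almost nothing to a classical link. Since $M$ is arbitrary, Corollary~\ref{cor:hard} excludes every constant ratio. Unless $\mathsf{P}=\mathsf{NP}$, it also shows that every efficiently computable relaxation of~\eqref{eq:fidelity} has an unbounded gap, in contrast with the linear program of~\cite{BF18}.

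\paragraph{Many uses of the channel}
The good case of the theorem involves a single use and no error, while the bad case covers all block lengths. The corollary therefore applies to every rate that lies between the one-shot zero-error quantum capacity and the private capacity. It concerns efficient approximation, and does not address the separate question of whether the regularized quantities are computable.

\subsection{A constant gap via coherent encoders}

Let $b=\lceil\log|X|\rceil$, and identify both $X$ and $[k]$ with subsets of $\FF_2^b$. We define a split measurement $\Lambda$ on $\CC^k\otimes\CC^X$ with one hidden bit. It has two kinds of public outcomes, which correspond to the two tests.
\begin{itemize}
\item \emph{Decoding test.} For $y\in Y$ and $\xi\in\FF_2^b$,
\[
\Lambda_{(y,\xi),u}=\frac{1}{2\cdot2^{b}}\sum_{i\in[k]:\ \xi\cdot i=u}\ \sum_{x\in X}W(y|x)\,\proj{i,x}.
\]
\item \emph{Pair test.} For $i,j\in[k]$, possibly equal, and $\xi\in\FF_2^b$,
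\[
\Lambda_{(i,j,\xi),u}=\frac{1}{8k\,2^b}\proj{v},\qquad
\ket{v}=\big(\ket{i}+(-1)^u\ket{j}\big)\otimes\sum_{x\in X}(-1)^{\xi\cdot x}\ket{x}.
\]
\end{itemize}
The operators of the decoding test sum to $I/2$. In the pair test, summing the first tensor factor of $\proj{v}$ over $i,j,u$ gives $4kI$, and summing the second over $\xi$ gives $2^bI$. These operators also sum to $I/2$. Thus $\Lambda$ is a POVM that performs each test with probability $1/2$.

\begin{lemma}\label{lem:base}
If $\rS(W,k)=1$, then $\val(\Lambda)=1$. If $\rS(W,k)\leq1-\gamma$, then $\val(\Lambda)\leq1-\gamma^2/16$.
\end{lemma}

\begin{proof}
If $\rS(W,k)=1$, then by~\eqref{eq:coverage} there are inputs $x_1,\dots,x_k$ whose output distributions have disjoint supports. Take the state $k^{-1/2}\sum_i\ket{i,x_i}$. In the decoding test, $y$ determines $i$ and hence $u=\xi\cdot i$. In the pair test, the amplitude of an outcome is proportional to $(-1)^{\xi\cdot x_i}+(-1)^{u+\xi\cdot x_j}$, which vanishes unless $u=\xi\cdot(x_i+x_j)$. In both tests the public part determines $u$.

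Now suppose that $\rS(W,k)\leq1-\gamma$, and let $\ket{\psi}=\sum_{i,x}\psi_{i,x}\ket{i,x}$ be a unit vector. Define
\[
p_i=\sum_x|\psi_{i,x}|^2,\qquad\tau=\frac12\sum_i\Big|p_i-\frac1k\Big| .
\]
Let $\beta_1,\beta_2\in[0,1]$ be the values of $\sum_z|\Pr[z,0]-\Pr[z,1]|$ conditioned on the decoding test and on the pair test, respectively. Then
\begin{equation}\label{eq:bias}
f_\Lambda(\proj{\psi})=\frac12+\frac{\beta_1+\beta_2}{4}.
\end{equation}

For the decoding test, let $\pi(i,y)=\sum_x|\psi_{i,x}|^2W(y|x)$. This is the joint law of message and output when the message has law $p$ and is sent with the randomized encoder $e(x|i)=|\psi_{i,x}|^2/p_i$. (If $p_i=0$, choose $e(\cdot|i)$ arbitrarily.) Replacing $p$ by the uniform law changes the success probability of any decoder by at most $\tau$. Hence $\sum_y\max_i\pi(i,y)\leq\rS(W,k)+\tau$. By the Cauchy--Schwarz inequality and Parseval's identity,
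\begin{equation}\label{eq:beta1}
\begin{aligned}
\beta_1=\sum_y\pi(y)\,\EE_\xi\Big|\sum_i(-1)^{\xi\cdot i}\pi(i|y)\Big|
&\leq\sum_y\pi(y)\Big(\sum_i\pi(i|y)^2\Big)^{1/2}\\
&\leq\Big(\sum_y\max_i\pi(i,y)\Big)^{1/2}\leq\sqrt{1-\gamma+\tau}.
\end{aligned}
\end{equation}

For the pair test, let $a_{i,\xi}=2^{-b/2}\sum_x(-1)^{\xi\cdot x}\psi_{i,x}$, so that $\sum_\xi|a_{i,\xi}|^2=p_i$. Conditioned on this test, the outcome $((i,j,\xi),u)$ has probability $\frac1{4k}|a_{i,\xi}+(-1)^ua_{j,\xi}|^2$. Therefore
\[
\beta_2=\frac1k\sum_{i,j,\xi}\big|\operatorname{Re}(a_{i,\xi}\overline{a_{j,\xi}})\big|
\leq\frac1k\sum_{i,j}\sqrt{p_ip_j}=s^2,\qquad\text{where } s=\sum_i\sqrt{p_i/k}.
\]
The Cauchy--Schwarz inequality also gives
\[
2\tau=\sum_i\big|\sqrt{p_i}-k^{-1/2}\big|\,\big(\sqrt{p_i}+k^{-1/2}\big)\leq\sqrt{(2-2s)(2+2s)},
\]
and so $\beta_2\leq s^2\leq1-\tau^2$.

If $\tau\geq\gamma/2$, then $\beta_2\leq1-\gamma^2/4$. Otherwise~\eqref{eq:beta1} gives $\beta_1\leq\sqrt{1-\gamma/2}\leq1-\gamma^2/4$. In both cases $\beta_1+\beta_2\leq2-\gamma^2/4$, and the claim follows from~\eqref{eq:bias}.
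\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} via subsampling}

Let $\Lambda$ be any split measurement with one hidden bit. Let $r,\ell\geq1$ be integers and put $K=\ell r$. We define a split measurement $\Gamma$ on $K$ copies of the system. It permutes the copies uniformly at random, without revealing the permutation, and applies $\Lambda$ to the first $r$ of them:
\begin{equation}\label{eq:gamma}
\Gamma_{(z_1,\dots,z_r),(u_1,\dots,u_r)}=\frac1{K!}\sum_{\Pi}\Pi^\dagger
\big(\Lambda_{z_1,u_1}\otimes\dots\otimes\Lambda_{z_r,u_r}\otimes I^{\otimes(K-r)}\big)\Pi .
\end{equation}
Here $\Pi$ runs over the unitaries that permute the copies. The bound below depends neither on the dimension nor on the number of public outcomes.

\begin{lemma}\label{lem:amplify}
If $\val(\Lambda)=1$, then $\val(\Gamma)=1$. In general,
\[
\val(\Gamma)^2\leq\val(\Lambda)^r+\sqrt{r/\ell}.
\]
\end{lemma}

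\begin{proof}
For the first claim, take $K$ copies of an optimal state for $\Lambda$.

For the second, fix an input state $\rho$, permute it at random, and measure all $K$ copies with $\Lambda$. The outcomes $O_j=(Z_j,U_j)$ form an exchangeable sequence, and $f_\Gamma(\rho)=\pg(U_1\dots U_r|Z_1\dots Z_r)$. For $0\leq t\leq K-1$, let
\[
h(t)=H(U_K|Z_K,O_1,\dots,O_t).
\]
This function is nonincreasing, and it takes values in $[0,1]$ because $U_K$ is a bit. By exchangeability, $H(U_j|Z_j,O_A)=h(|A|)$ whenever $j\notin A$. The $\ell$ numbers $h(t)-h(t+r-1)$ with $t\in\{0,r,\dots,(\ell-1)r\}$ sum to at most $1$. We can thus fix such a $t$ with
\begin{equation}\label{eq:flat}
h(t)-h(t+r-1)\leq1/\ell .
\end{equation}

Let $J=\{t+1,\dots,t+r\}$ and $T=(O_1,\dots,O_t,Z_J)$. For each value of $T$, we compare two distributions on $\FF_2^J$. The first, $\mu_T$, is the conditional law of $U_J$ given $T$. The second is
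\[
\nu_T(u_J)=\prod_{j\in J}\Pr[U_j=u_j\mid Z_j=z_j,\ O_{<j}=o_{<j}],
\]
where $z_j$ and $o_{<j}$ are read off from $T$ and $u_J$. A conditional law given a null event is taken to be uniform. Summing over $u_{t+r},\dots,u_{t+1}$ in this order shows that $\nu_T$ is a probability distribution.

The two distributions are close on average. Indeed,
\[
H(U_J|T)\geq\sum_{j\in J}H(U_j|T,U_{J\setminus\{j\}})=r\,h(t+r-1),
\]
so by~\eqref{eq:flat} their relative entropy satisfies
\[
\EE\,D(\mu_T\|\nu_T)=\sum_{j\in J}H(U_j|Z_j,O_{<j})-H(U_J|T)\leq r\,h(t)-r\,h(t+r-1)\leq\frac r\ell .
\]
Pinsker's and Jensen's inequalities then give
\begin{equation}\label{eq:tv}
\EE\,\tfrac12\|\mu_T-\nu_T\|_1\leq\sqrt{r/\ell}.
\end{equation}

Next, write $\nu_T(U_J)=\prod_{j\in J}q_j$, where $q_j$ is the conditional probability of the observed value of $U_j$ given $Z_j$ and $O_{<j}$. The variable $q_j$ is a function of $O_1,\dots,O_j$. Conditioned on $O_{<j}$, the $j$-th copy is in some state $\rho'$ before it is measured. With $w(z,u)=\tr(\Lambda_{z,u}\rho')$, we have
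\[
\EE[q_j\mid O_{<j}]=\sum_{z,u}w(z,u)\,w(u|z)\leq\sum_z\max_uw(z,u)\leq\val(\Lambda).
\]
Removing the factors one at a time, starting from the last, gives
\begin{equation}\label{eq:product}
\EE\sum_{u}\mu_T(u)\nu_T(u)=\EE\prod_{j\in J}q_j\leq\val(\Lambda)^r .
\end{equation}

Finally, exchangeability gives $f_\Gamma(\rho)=\pg(U_J|Z_J)\leq\pg(U_J|T)=\EE\max_u\mu_T(u)$. Hence
\[
f_\Gamma(\rho)^2\leq\EE\sum_u\mu_T(u)^2\leq\EE\sum_u\mu_T(u)\nu_T(u)+\EE\,\tfrac12\|\mu_T-\nu_T\|_1 ,
\]
where the last step uses $0\leq\mu_T(u)\leq1$. The lemma follows from~\eqref{eq:tv} and~\eqref{eq:product}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\delta\in(0,1)$ such that $\eta=\eta(\delta)$ satisfies $\eta\leq\eps$ and $2^m\sqrt{2\eta}\leq\eps$. Then choose integers $r$ and $\ell$ with
\[
(1-\gamma^2/16)^r\leq\delta^2/2\qquad\text{and}\qquad\ell\geq4r/\delta^4 .
\]
These constants depend only on $m$, $\gamma$ and $\eps$. Given $(W,k)$, form the measurement $\Lambda$ of Lemma~\ref{lem:base}, then $\Gamma$ as in~\eqref{eq:gamma}, and return $\cN=\cN_{\Gamma,m}$.

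The input dimension of $\cN$ is $2^m(k|X|)^{\ell r}$, and its output dimension is $2^{m+2mr}\big(2^b(|Y|+k^2)\big)^r$. Both are polynomial in $|X|$ and $|Y|$. The entries of the Choi matrix are rational, and~\eqref{eq:channel} and~\eqref{eq:gamma} compute them in polynomial time.

If $\rS(W,k)=1$, the two lemmas give $\val(\Gamma)=1$. If $\rS(W,k)\leq1-\gamma$, they give $\val(\Gamma)^2\leq\delta^2/2+\delta^2/2$, so $\val(\Gamma)\leq\delta$. Proposition~\ref{prop:channel} now yields~\eqref{eq:yes} and~\eqref{eq:no}.
\end{proof}

\subsection{Tightness of Theorem~\ref{thm:main}}

We now compare the theorem with algorithms that ignore the channel. Let $d\geq2$ be the larger of the input and output dimensions of $\cN$. Since $0\leq\rQ(\cN)\leq\rP(\cN)\leq\log d$, the answer $0$ approximates both capacities within an additive error $\log d$.

\begin{proposition}\label{prop:tight}
\leavevmode
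\begin{enumerate}
\item[(i)] For every fixed $M\geq2$, the ratio $1/M$ for $\rF^{\to}(\cN,M)$ is achievable in polynomial time. No larger ratio is achievable unless $\mathsf{P}=\mathsf{NP}$.
\item[(ii)] Let $\alpha\in(0,1)$. If $\rQ$ or $\rP$ can be approximated in polynomial time within an additive error $(\log d)^{1-\alpha}$, then every problem in NP can be solved in time $2^{(\log N)^{O(1)}}$ on inputs of length $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), measuring in the computational basis and sending the outcome classically gives fidelity $1/M\geq\rF^{\to}(\cN,M)/M$. The converse is part of Corollary~\ref{cor:hard}.

For (ii), apply the reduction of Corollary~\ref{cor:hard} with $m=1$ and $\eps=1/4$ to an input of length $N$. It gives a channel $\cN$ of dimension $d_0\leq N^{O(1)}$. Let $t=\lceil(4\log d_0)^{1/\alpha}\rceil$. The channel $\cN^{\otimes t}$ has dimension $d=d_0^t$, and its Choi matrix can be written down in time $2^{(\log N)^{O(1)}}$. By Fact~\ref{fact:cap}, its capacities equal $t$ in the first case and are at most $t/4$ in the second. The error of the algorithm is at most
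\[
(\log d)^{1-\alpha}\leq t^{1-\alpha}\log d_0\leq t/4 .
\]
Its output is therefore at least $3t/4$ in the first case and at most $t/2$ in the second.
\end{proof}

\section{Discussion}

The coverage structure found by Barman and Fawzi gives classical channel coding both a constant-factor algorithm and a constant hardness gap. For quantum information, the gap can be amplified without limit, so no such algorithm exists unless $\mathsf{P}=\mathsf{NP}$. The reason is that a quantum input can hold an entire encoder in superposition, and the channel can penalize a sender who does not spread over all messages. Hardness already appears when the output is one qubit together with a classical register.

Some finer questions remain. Without classical assistance and for fixed $M$, the trivial ratio is $1/M^2$, and we have not located the threshold within $[1/M^2,1/M]$. Our channels can carry classical information in their public outcome, so the argument gives no hardness for the classical capacity. Finally, the capacity in~\eqref{eq:no} is small but need not vanish. It would be interesting to obtain the same gap with $\rQ(\cN)=0$.

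\appendix

\section{Results used from the literature}
\label{sec:facts}

All systems are finite dimensional. For a classical variable $U$ and a system $E$, we write $\pg(U|E)$ for the largest probability of guessing $U$ by measuring $E$. We use freely the chain rules, data processing, Pinsker's inequality, and the bound $\bra{\Phi}\omega\ket{\Phi}\leq1/M$ for separable states $\omega$. The other results are listed here.

\begin{fact}[Hardness of coverage~\cite{Fei98}; see~\cite{FLT04} for equal set sizes]\label{fact:feige}
Let an instance consist of a finite set $Y$, subsets $\{T_x\}_{x\in X}$ of $Y$ and an integer $k\leq|X|$, where $|T_x|=|Y|/k$ for all $x$. It is NP-hard to distinguish instances in which some $k$ of the sets partition $Y$ from instances in which any $k$ of them cover at most $\frac23|Y|$ elements. The constant $\frac23$ can be replaced by any constant in $(1-e^{-1},1)$.
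\end{fact}

\begin{fact}[Leftover hashing~\cite{Ren05,KRS09,TSSR11}]\label{fact:hash}
Let $U\in\FF_2^r$ be classical and let $E$ be a quantum system. Let $V\in\FF_2^{2m\times r}$ be uniform and independent of $UE$. Then the state of $(VU,V,E)$ is within trace distance $2^m\sqrt{\pg(U|E)}$ of the state in which $VU$ is replaced by a uniform string independent of $VE$.
\end{fact}

\begin{fact}[Continuity of conditional entropy~\cite{AF04,Win16}]\label{fact:cont}
If $B$ consists of $m$ qubits and the states $\rho_{BE}$ and $\omega_{BE}$ have trace distance $\Delta$, then $|H(B|E)_\rho-H(B|E)_\omega|\leq\varphi(\Delta)$, with $\varphi$ as in~\eqref{eq:eta}.
\end{fact}

\begin{fact}[Capacity formulas~\cite{Dev05,CWY04}]\label{fact:cap}
Let $\cN$ have output $B'$ and environment $E$. Let $\rQ^{(1)}(\cN)$ be the maximum of $H(B')-H(E)$ over input states. Let $\rP^{(1)}(\cN)$ be the maximum of $I(\Theta;B')-I(\Theta;E)$ over ensembles of input states with classical label $\Theta$. Then
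\[
\rQ(\cN)=\lim_{n\to\infty}\frac1n\rQ^{(1)}(\cN^{\otimes n}),\qquad
\rP(\cN)=\lim_{n\to\infty}\frac1n\rP^{(1)}(\cN^{\otimes n}),
\]
and $\rQ^{(1)}(\cN)\leq\rQ(\cN)\leq\rP(\cN)$. In particular, $\rQ(\cN^{\otimes t})=t\,\rQ(\cN)$ and $\rP(\cN^{\otimes t})=t\,\rP(\cN)$.
\end{fact}

\end{document}
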